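# Uniqueness of cylindrical limits of Ricci-flat manifolds with linear volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a complete Ricci-flat manifold with linear volume growth has one smooth, full-dimensional cylindrical limit at infinity, then it converges to that cylinder in $C^\infty$ at a polynomial rate. This proves a conjecture of Yan and Zhu. The main new tool is an almost monotone virial vector field for an arbitrary real analytic potential.

## 1. Introduction

An *asymptotic limit* of a complete manifold $(M^n,g)$ is a pointed Gromov–Hausdorff limit of $(M,g,x_i)$ with $x_i\to\infty$. Suppose that $\mathrm{Ric}\ge0$, that $M$ has linear volume growth, and that $M$ is noncollapsed, meaning $\inf_x\operatorname{vol}B_1(x)>0$. Then every asymptotic limit is a cylinder $\mathbb R\times N$ with $N$ compact, but $N$ need not be unique [So, Z].

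For Ricci-flat $M$, by analogy with the theorem of Colding–Minicozzi on cones [CM], Yan and Zhu conjectured that *if one asymptotic limit is smooth, then the asymptotic limit is unique* [YZ1, §1.2]. The best previous results are theirs. Both assume noncollapsing and linear volume growth.

* [YZ2, Theorem 1.1] gives uniqueness and a polynomial Gromov–Hausdorff rate when one limit is smooth and, in addition, the end carries a harmonic function whose difference from a Busemann function tends to zero.
* The main theorem of [YZ1] (revised version) gives uniqueness and an exponential rate when $\sup_x\int_{B_1(x)}|\mathrm{Rm}|^{n/2}<\infty$ and one limit has an integrable cross section.

We prove the conjecture, with a rate and without assuming noncollapsing.

**Theorem 1.** *Let $(M^n,g)$ be complete, connected and Ricci-flat, with*
$$\liminf_{r\to\infty}r^{-1}\operatorname{vol}B_r(o)<\infty .$$
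*Suppose that one asymptotic limit is $(\mathbb R\times N,ds^2+g_0)$, where $(N,g_0)$ is a closed smooth Riemannian $(n-1)$-manifold. Then either $M$ is isometric to this cylinder, or there are a compact domain $D$ and a diffeomorphism $\Phi:[1,\infty)\times N\to M\setminus\operatorname{int}D$ such that*
$$\|\Phi^*g-(dt^2+g_0)\|_{C^j([t,t+1]\times N)}\le C_j\,t^{-\beta}\qquad\text{for all }j\ge0,\ t\ge1 .$$
*The exponent $\beta>0$ depends only on $(N,g_0)$, and the coordinate $t$ is harmonic. In particular, the asymptotic limit is unique.*

This removes the harmonic function hypothesis of [YZ2] and upgrades the convergence to $C^\infty$. It also shows that $M$ is noncollapsed with bounded curvature. Hence, when the smooth cross section is integrable, the exponential rate of [YZ1] holds without any curvature hypothesis. We do not treat singular cross sections.

Near a cylinder, the Einstein equations reduce approximately to an *undamped* Newton equation $\ddot z=2\nabla V(z)$ with $V$ analytic. Its solutions can oscillate, so the usual Łojasiewicz–Simon argument does not apply directly. We replace it by the following result.

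**Theorem 2.** *Let $V$ be real analytic near $0\in\mathbb R^k$. There are a neighbourhood $U$ of $0$ and a constant $C$ with the following property. For each $\kappa\in(0,1)$ there are $\alpha,\sigma_0\in(0,1)$ such that, for every $\sigma\in(0,\sigma_0)$, some smooth $W:U\to\mathbb R^k$ satisfies*
$$|W|\le\sigma^\alpha,\qquad \|DW\|\le2,\qquad \langle DW\,v,v\rangle\ge-\kappa|v|^2\quad(v\in\mathbb R^k),$$
$$\Big|dV(W)-\frac{V\log|V|}{\log\sigma}\Big|\le\kappa|V|+C\sigma .$$

Here $0\log0=0$. Fields of this kind come from work of Chetaev and Palamodov [Pal] on instability in mechanics. Palamodov's construction for general analytic potentials is reported to be incomplete [BP], and we do not use it. Our construction adapts the Mostowski–Parusiński method of extending Lipschitz vector fields over skeleta [Par]. We take the use of the Bochner identity on the end from [YZ2], the use of the Gauss constraint from [YZ1], and the finite-dimensional reduction from [Ko, Si]. No theorem of [YZ1, YZ2] is used in the proofs of Theorems 1 and 2.

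## 2. Proof of Theorem 2

### 2.1. Subanalytic preliminaries

"Definable" means globally subanalytic. We use $C^1$ cell decomposition and the Łojasiewicz inequality [DM], together with two further known results.

**(P) Preparation** ([LR]; see [ClM, §2]). Given finitely many definable functions on a definable set in $\mathbb R^k_x\times\mathbb R_y$, one can partition the set into finitely many graphs and bands over definable bases so that the following holds. On each band there is a definable $\theta(x)$ such that $s=y-\theta(x)$ never vanishes and each given function has the form
$$a(x)|s|^r\,\Upsilon(m_1,\dots,m_l),\qquad m_i=a_i(x)|s|^{r_i}.$$
Here $a,a_i$ are definable, the exponents are rational, the $m_i$ are bounded, and $\Upsilon$ is analytic and nonzero on the closure of the image of $(m_1,\dots,m_l)$. A band is a set whose fibres over its base are open intervals.

**(L)** If $Y$ is compact and definable of dimension $j\ge1$, there is a nonempty compact definable $Y'\subset Y$ with $\dim Y'<j$ such that $Y\setminus Y'$ is a $j$-dimensional $C^1$ submanifold and
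$$\|P_y-P_{y'}\|\le C\,|y-y'|/\operatorname{dist}(y,Y')\qquad(y,y'\in Y\setminus Y').$$
Here $P_y$ is orthogonal projection onto the tangent space. This is one of the defining conditions of a Lipschitz stratification, which exists by [Par]; see condition (m2) with $m=1$ in [HY, §1.2]. The estimate persists when $Y'$ is enlarged.

A *system* on a definable set is a finite partition into definable $C^1$ submanifolds, called pieces, with finitely many nowhere vanishing definable $C^1$ functions on each piece. Let $T_y$ be the tangent space of the piece through $y$. Define a seminorm on $T_y\times\mathbb R$ by
$$[v,\tau]_y=|\tau|+\max_f\Big|\frac{df(v)}{f(y)}+\tau\log|f(y)|\Big|,$$
where $f$ runs over the functions of that piece and an empty maximum is zero.

**Lemma 3.** *Given a system on $\Gamma\subset\mathbb R^k\times\mathbb R^l$, there are a system on its projection to $\mathbb R^k$ and a constant $C$ with the following property. For all $(x,y)\in\Gamma$, $w\in T_x$ and $\tau\in\mathbb R$, there is $v$ with $(w,v)\in T_{(x,y)}$ and*
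$$[(w,v),\tau]_{(x,y)}\le C[w,\tau]_x .$$

*Proof.* By iteration, assume $l=1$. Apply (P) to each piece. On a graph $y=\xi(x)$, record $\xi$ and the functions $f(x,\xi(x))$. On a band, record $\theta$ and all the $a,a_i$. Partition the projection into $C^1$ manifolds, compatibly with all bases, so that each recorded function is $C^1$ and either identically zero or nowhere zero on each piece of its domain. The nonzero ones form the new system.

On a graph, take $v=d\xi(w)$. On a band, choose $v$ so that $ds(w,v)=-\tau s\log|s|$. For every nonzero monomial $m=a(x)|s|^r$ that occurs, evaluation on $(w,v)$ gives
$$\frac{dm}{m}+\tau\log|m|=\frac{da}{a}+\tau\log|a|=O([w,\tau]_x).$$
For the bounded monomials, $m_i\log|m_i|$ is bounded, so $dm_i=O([w,\tau]_x)$. Thus $d\Upsilon/\Upsilon+\tau\log|\Upsilon|=O([w,\tau]_x)$. Adding the monomial and unit contributions proves the lemma. ∎

**Lemma 4.** *If $Y$ in* (L) *carries a system, then $Y'$ can be chosen so that, for $y\notin Y'$, the space $T_y$ is the tangent space of $Y$ and*
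$$[v,0]_y\le C|v|/\operatorname{dist}(y,Y')\qquad(v\in T_y).$$

*Proof.* Choose an exceptional set $Y_0$ as in (L) containing all pieces of dimension less than $j$. Each piece then meets $Y\setminus Y_0$ in a relatively open set. Take a function $f$ of the system and extend it by $1$ to the other pieces.

Put $d_0=\operatorname{dist}(\cdot,Y_0)$. The Łojasiewicz inequality gives $|f|+|\nabla f|\le Cd_0^{1-l}$ on $Y\setminus Y_0$ for some integer $l\ge1$. Hence $F=d_0^lf$, extended by zero, is continuous on $Y$. Outside a compact definable $Y_1\supset Y_0$ of dimension less than $j$, the function $d_0|_Y$ is $C^1$ and $\nabla F$ is bounded.

Apply (L) to $(Y\times\{0\})\cup\operatorname{graph}F$. Let $Y'$ contain $Y_1$ and the projection of the resulting exceptional set. Comparing the tangent spaces at $(y,0)$ and $(y,F(y))$ gives
$$|\nabla F(y)|\le C|F(y)|/\operatorname{dist}(y,Y').$$
Since $|\nabla\log d_0|\le1/\operatorname{dist}(\cdot,Y')$, the same bound holds for $f$. Take the union of these sets $Y'$ over all $f$. ∎

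### 2.2. A log-Lipschitz field

Write $\lambda(r)=\log(1/r)$. We repeatedly use that $x|\log x|$ is bounded on bounded subsets of $(0,\infty)$. Fix a closed ball $B\subset\mathbb R^k$ of diameter at most $1$.

**Proposition 5.** *Let $Y\subset B$ be compact and definable, with a system. There are a constant $C$, vectors $X(y)\in T_y$, and symmetric matrices $S(y,r)$, for $y\in Y$ and $0<r\le1$, with the following properties. Put $\bar S(y,r)=\lambda(r)I-S(y,r)$.*

* **(a)** $0\le S(y,r)\le\lambda(r)I$ *and* $\|S(y,r)-S(y,r')\|\le|\log(r/r')|$.
* **(b)** $\|S(y,r)-S(y',r)\|\le C$ *if* $|y-y'|\le r$.
* **(c)** $|X(y)-X(y')-S(y,r)(y-y')|\le Cr$ *if* $|y-y'|=r$.
* **(d)** $[X(y),1]_y\le C$.
* **(e)** *If $|\xi|\le r$, there is $v\in T_y$ with $[v,0]_y\le C$ and $|\bar S(y,r)\xi-v|\le Cr$.*
* **(f)** *For each $\rho\in(0,1/3]$, with $\Lambda=\lambda(\rho)$, there is a field $Z(y)\in T_y$ with*
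$$|Z-X|\le C\rho\Lambda,\qquad\operatorname{Lip}Z\le C\Lambda,\qquad[Z(y),0]_y\le C\Lambda .$$

By (a), the inequalities (b) and (c) then hold whenever $|y-y'|\le10r$, with a larger $C$.

*Proof.* We use induction on $\dim Y$. If $Y$ is finite, take $X=Z=0$ and $S=\lambda(r)I$. Otherwise choose $Y'$ by Lemma 4.

**Step 1: the system on $Y'$.** Partition $Y'\times Y\times Y$, with coordinates $(a,y,y')$, into $C^1$ manifolds compatibly with the pieces in the last two factors. Arrange that each coordinate of $y-a$ and of $y-y'$ is identically zero or nowhere zero on each piece. As functions, take these nonzero coordinates and the functions $f(y)$ of the given system.

Lemma 3 yields a system on $Y'$, with tangent spaces $T'_a$ and seminorms $[\cdot,\cdot]'_a$. For any $(a,y,y')$, $w\in T'_a$ and $\tau$, put $L=[w,\tau]'_a$. Then there are $v\in T_y$ and $v'\in T_{y'}$ with
$$\begin{aligned}
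[v,\tau]_y&\le CL,\\
v-w&=\tau\lambda(|y-a|)(y-a)+O(L|y-a|),\\
v-v'&=\tau\lambda(|y-y'|)(y-y')+O(L|y-y'|).
\end{aligned}\tag{1}$$
To pass from coordinates to vectors we used $|s_i|\log(|s|/|s_i|)\le|s|$.

Apply the induction hypothesis to $Y'$ with this system. Taking $y=a$ in (1) forces $v=w$. So (a)–(f) hold on $Y'$ with the tangent spaces and seminorms of the original system as well.

For $x\in B$, let $d_x=\operatorname{dist}(x,Y')$ and choose a nearest point $a_x\in Y'$. We write $a,d$ for the point under discussion and $a',d'$ for a primed point.

**Step 2: an ambient extension.** For $x\in B\setminus Y'$ we have $x-a\perp T'_a$. By (e) for the system on $Y'$ and the symmetry of $\bar S$,
$$|\bar S(a,d)(x-a)|\le Cd.\tag{2}$$
Let $L_x$ be the affine map $L_x(\cdot)=X(a)+S(a,d)(\cdot-a)$. If $x'\in B$ and $|x-x'|\le d/2$, then $|a-a'|\le3d$, and (a)–(c) give
$$\|DL_x-DL_{x'}\|\le C,\qquad|L_x(x)-L_{x'}(x)|\le Cd .$$

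Take a Whitney partition of unity $\{\chi_i\}$ on $\mathbb R^k\setminus Y'$. It has bounded overlap, and for $x\in\operatorname{supp}\chi_i$ we have $\operatorname{diam}\operatorname{supp}\chi_i\le d_x/2$ and $|\nabla\chi_i(x)|\le C/d_x$. For each support meeting $B$, choose $x_i$ in the intersection. Set $\tilde X=\sum\chi_iL_{x_i}$ on $B\setminus Y'$. The preceding estimates and (2) give
$$\tilde X(x)=X(a)+\lambda(d)(x-a)+O(d),\qquad D\tilde X(x)=S(a,d)+O(1).\tag{3}$$

**Step 3: the definition, and (a), (d), (e).** For $y\in Y\setminus Y'$, put $P_y^\perp=I-P_y$ and define
$$X(y)=P_y\tilde X(y),\qquad
S(y,r)=\begin{cases}S(a,r),&r\ge d,\\ S(a,d)+\log(d/r)P_y^\perp,&r\le d.\end{cases}$$
Property (a) is immediate.

Apply (1) with $(w,\tau)=(X(a),1)$ and any $y'$. By (3), $\tilde X(y)-v=O(d)$. Thus $X(y)-v=P_y(\tilde X(y)-v)$ is a tangent vector of size $O(d)$, and Lemma 4 proves (d). Using (2), we also obtain
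$$X(y)=X(a)+S(a,d)(y-a)+O(d).\tag{4}$$

For $r\ge d$, property (e) follows by lifting the vector supplied by (e) at $a$, using (1) with $\tau=0$. For $r<d$ and $|\xi|\le r$, write
$$\bar S(y,r)\xi=\frac rd\,\bar S(y,d)\Big(\frac dr\xi\Big)+\log(d/r)P_y\xi .$$
The first term is covered by the case $r=d$. The second is tangent and has size at most $d$, so Lemma 4 applies. This proves (e). In particular,
$$\|P_y^\perp\bar S(y,r)\|\le C.\tag{5}$$

**Step 4: (b) and (c).** Let $y,y'\in Y$. Assume $|y-y'|\le r$ when proving (b), and $|y-y'|=r$ when proving (c).

Suppose first that $d,d'\le4r$. Then $|a-a'|\le9r$ and $S(y,r)=S(a,r)+O(1)$. By (4) and (a),
$$X(y)=X(a)+S(a,r)(y-a)+O(r).$$
The same statements hold at $y'$. So (b) and (c) follow from their versions on $Y'$.

Otherwise $d,d'>3r$ and $d/d'\in[3/4,4/3]$. Then $S(a,d)=S(a',d')+O(1)$, while (L) gives $\|P_y-P_{y'}\|\le Cr/d$. This proves (b).

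For (c), take $v,v'$ from (1) with $(w,\tau)=(X(a),1)$. Since they are tangent,
$$X(y)-X(y')=P_{y'}^\perp(v-v')+P_{y'}\big(\tilde X(y)-\tilde X(y')\big)+(P_y-P_{y'})\big(\tilde X(y)-v\big).\tag{6}$$
The last term is $O(r)$. Use (1) for the first term, and integrate (3) along the segment for the second. This gives
$$X(y)-X(y')=\big(\lambda(r)P_{y'}^\perp+P_{y'}S(y',d')\big)(y-y')+O(r).$$
The matrix in parentheses equals $S(y',r)+P_{y'}^\perp\bar S(y',d')$. Now (5) and (b) prove (c).

**Step 5: (f).** By (a) and (c), $|X(y)-X(y')|\le C\Lambda(|y-y'|+\rho)$ on $Y$. The coordinatewise infima
$$X_i^\flat(y)=\inf_{y'\in Y}\big(X_i(y')+C\Lambda|y-y'|\big)$$
therefore define an $O(\Lambda)$-Lipschitz map within $O(\rho\Lambda)$ of $X$.

Let $Z$ be the field on $Y'$ given by induction. Extend $Z-X^\flat$ from $Y'$ to $Y$, preserving the supremum and Lipschitz bounds of each coordinate, and add $X^\flat$. We obtain an $O(\Lambda)$-Lipschitz extension $\tilde Z$ of $Z$ with $\tilde Z-X=O(\rho\Lambda)$. Set $Z(y)=P_y\tilde Z(y)$ for $y\notin Y'$. Since $X$ is tangent, $Z-X=O(\rho\Lambda)$.

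Apply (1) with $(w,\tau)=(Z(a),0)$. Then $\tilde Z(y)-v=O(\Lambda d)$. As in Step 3, it follows that $[Z(y),0]_y\le C\Lambda$ and $Z(y)=Z(a)+O(\Lambda d)$. The latter gives the Lipschitz bound when $d,d'\le4|y-y'|$. In the remaining case, use (6) with $Z,\tilde Z$ in place of $X,\tilde X$. Each of its three terms is $O(\Lambda|y-y'|)$. ∎

### 2.3. Conclusion of the proof

Take $Y=B$, centred at $0$ and small enough that $V$ is analytic near $B$. Partition $B$ so that $V$ is identically zero or nowhere zero on each piece. On pieces of the second kind, take $V$ as the only function. Proposition 5 with $\rho=\sigma^\alpha$ gives
$$|dV(X)+V\log|V||\le C|V|,\qquad|dV(Z)|\le C\alpha\lambda(\sigma)|V| .$$
On the zero set of $V$, these hold by tangency.

Let $U$ be the concentric open ball of half the radius, and let $\phi_\sigma$ be a standard mollifier supported in $B_\sigma(0)$. Set
$$W=\lambda(\sigma)^{-1}(X-Z)*\phi_\sigma .$$
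By (a), (c) and (f),
$$|W|\le C\alpha\sigma^\alpha,\qquad
W=\frac{X-Z}{\lambda(\sigma)}+O(\sigma),\qquad
DW(x)=\frac{S(x,\sigma)}{\lambda(\sigma)}+O\Big(\alpha+\frac1{\lambda(\sigma)}\Big).$$
All constants depend only on $V$, and $0\le S(x,\sigma)/\lambda(\sigma)\le I$. Choose $\alpha$ small in terms of $\kappa$, and then $\sigma_0$ small. This proves Theorem 2. ∎

## 3. A harmonic function on the end

We now assume the hypotheses of Theorem 1. If $M$ has more than one end, it is a cylinder by the splitting theorem. If $n\le3$, then $M$ is flat, hence a flat Euclidean vector bundle over a closed flat manifold. The volume bound forces rank one, so $M$ is a product outside a compact set. We may therefore assume that $M$ has one end and that $m=n-1\ge3$.

Gromov–Hausdorff convergence of Ricci-flat $n$-manifolds to a smooth $n$-manifold is smooth ([An], [CC2, §7]). So $g_0$ is Ricci-flat, and there are embeddings $F_i:[-L_i,L_i]\times N\to M$ around $x_i$, with $L_i\to\infty$, such that $F_i^*g\to ds^2+g_0$ smoothly on compact sets. By separation of variables, every Lipschitz harmonic function on $\mathbb R\times N$ is an affine function of $s$.

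**Lemma 6.** *After passing to a subsequence and orienting $s$ suitably, there are a proper Lipschitz harmonic function $u\ge0$ outside a compact domain and numbers $t_i\to\infty$ such that:*

* *$u\circ F_i-t_i\to s$ smoothly on compact sets;*
* *$\{|u-t_i|\le1\}\subset F_i([-2,2]\times N)$;*
* *the flux of $\nabla u$ through each regular level is $\operatorname{vol}N$;*
* *$\int(1+u)|\nabla^2u|^2<\infty$.*

*Proof.* The hypersurface $F_i(\{0\}\times N)$ separates $M$. Otherwise, cutting along it and gluing three copies cyclically would give a complete Ricci-flat manifold with at least three ends. So it bounds a compact domain $D_i$. Orient $s$ to point out of $D_i$.

We claim that the $D_i$ exhaust $M$. Let $f$ be a Busemann function. It is $1$-Lipschitz, and $\mu=\Delta f$ is a nonnegative measure. Testing with a distance cutoff gives $\mu(B_r(o))\le\operatorname{vol}B_{2r}(o)/r$, so $\mu(M)<\infty$. Hence $f\circ F_i-f(x_i)$ subconverges to a Lipschitz harmonic function $cs+c'$. Since $f$ grows at unit rate along a ray from each point, $|c|=1$.

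Let $\zeta_i$ equal $1$ on $D_i$, equal $1-s$ on $F_i([0,1]\times N)$, and vanish elsewhere. Then
$$0\le\int\zeta_i\,d\mu=-\int\langle\nabla\zeta_i,\nabla f\rangle\longrightarrow c\operatorname{vol}N .$$
So $c=1$. As $\mu$ is finite, $D_i$ meets a fixed compact set for all large $i$. Since $\partial D_i$ diverges, the claim follows.

Let $u_j$ be harmonic on $D_j\setminus D_1$, zero on $\partial D_1$, constant on $\partial D_j$, and of outward flux $\operatorname{vol}N$. The boundary collars have uniformly controlled geometry. The Harnack inequality, Hopf's lemma and boundary gradient estimates, applied to $u_j$ and $\max u_j-u_j$, give $\sup|\nabla u_j|\le C\inf|\nabla u_j|$ on each boundary component. The flux normalization then bounds $|\nabla u_j|$ on the boundary. Since $|\nabla u_j|^2$ is subharmonic, the bound holds everywhere.

A subsequence converges to a Lipschitz harmonic function $u\ge0$ with the same flux, vanishing on $\partial D_1$. Its limits on the necks are affine, with slope $1$ by the flux normalization. So $u\circ F_i-t_i\to s$ for suitable constants $t_i$.

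Let $D_i^\pm$ be the domains bounded by $F_i(\{\pm2\}\times N)$. Pass to a subsequence of large indices with $D_i^+\subset D_{i+1}^-$ and $|u\circ F_i-t_i-s|<1/4$ for $|s|\le2$. The maximum principle gives $u\le t_i-7/4$ on $D_i^-\setminus D_1$, and hence $t_{i+1}\ge t_i+7/2$. The minimum principle then gives $u\ge t_i+7/4$ outside $D_i^+$. This proves properness and the stated containment.

Finally, put $w=|\nabla u|^2$, so that $\Delta w=2|\nabla^2u|^2$. The function $u(1-u/t_i)$ is superharmonic on $\{u\le t_i\}$ and vanishes on its boundary. Green's formula gives
$$2\int_{\{u\le t_i\}}u(1-u/t_i)|\nabla^2u|^2\le\int_{\{u=0\}\cup\{u=t_i\}}w|\nabla u|\le2\operatorname{vol}N\cdot\sup w .$$
Let $i\to\infty$. ∎

Keep the notation $w=|\nabla u|^2$, and set
$$\Sigma_t=\{u=t\},\qquad\mathcal H(t)=\int_{\{u\ge t\}}|\nabla^2u|^2,\qquad\varepsilon(t)^2=\int e^{-|u-t|}|\nabla^2u|^2 .$$
Then $\varepsilon\to0$ and $|(\varepsilon^2)'|\le\varepsilon^2$ almost everywhere. With $\nu=\nabla u/|\nabla u|$, the divergence theorem between a regular level $t$ and $t_i\to\infty$ gives
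$$\int_{\Sigma_t}\partial_\nu w=-2\mathcal H(t).\tag{7}$$

From now on, constants $C$ and $O(\cdot)$ depend only on $(N,g_0)$ and the number of derivatives involved. Put $K=1+\max|\mathrm{Rm}_{g_0}|+\operatorname{diam}N$. Call a level $t$ *good* if $1/2<|\nabla u|<2$ and $|\mathrm{Rm}_g|<K$ on $\Sigma_t$, and $\Sigma_t$ has intrinsic diameter less than $K$. This is an open condition.

**Lemma 7.** *If $t$ is sufficiently large and all levels in $[t-1,t]$ are good, then $|\nabla^{j+2}u|\le C_j\varepsilon(t)$ on $\Sigma_t$ for all $j\ge0$.*

*Proof.* The slab $\{t-1\le u\le t\}$ has diameter at most $K+4$. By the flux normalization, its volume is at least $\operatorname{vol}N/4$. So unit balls centred on $\Sigma_t$ have a uniform lower volume bound.

Take any such levels $\tau_i\to\infty$ and points $y_i\in\Sigma_{\tau_i}$. On every ball $B_R(y_i)$, the Hessian of $u$ tends to zero in $L^2$. By the Poincaré inequality, along a subsequence $|\nabla u|$ tends in mean to a constant $c\in[1/2,2]$. By the Cheeger–Colding theorem on harmonic almost splitting functions [CC1], $(M,y_i)$ subconverges to a metric product $\mathbb R\times Y$, with $u-\tau_i\to cs$.

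The region $\{-1<cs<0\}$ is a noncollapsed limit of Ricci-flat regions with $|\mathrm{Rm}|<K$. It is therefore smooth with $|\mathrm{Rm}|\le K$. By translation invariance, the same holds on the whole product, so the convergence is smooth everywhere.

It follows that, for $t$ large as in the statement, $|\mathrm{Rm}|\le2K$ and $|\nabla u|\le3$ on unit balls centred on $\Sigma_t$. On such a ball, $\int|\nabla^2u|^2\le e^3\varepsilon(t)^2$. Now apply interior estimates to $\Delta\nabla^2u=\mathrm{Rm}*\nabla^2u$. ∎

### The continuity argument

Fix an integer $l>m/2+3$. Let $\delta>0$ be small; it will be fixed in §5, depending only on $(N,g_0)$. Until then, all constants are independent of $\delta$.

Choose $i$ large and replace $u$ by $u-t_i$. By Lemma 6, we can arrange the following:

* The levels in $[-1,0]$ are good, and every $t\ge0$ is large enough for Lemma 7.
* $\Sigma_0$ is identified with $N$ so that its metric and $\ell=|\nabla u|^{-1}$ are within $\delta$ of $g_0$ and $1$ in $C^{l+5}$.
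* The number $\eta\ge0$ defined by $\eta^2=\varepsilon(0)^2+\int_{\{u\ge0\}}(1+u)|\nabla^2u|^2$ is as small as we wish. In particular, $\eta\le\delta$.

For $t\ge0$ we have $\varepsilon(t)\le\eta$ and $t\mathcal H(t)\le\eta^2$. Splitting the integral defining $\varepsilon^2$ at $u=T/4$ gives, for $T\ge1$,
$$\sup_{t\ge T/2}\varepsilon^2+\int_{T/2}^\infty\varepsilon^2\le3\mathcal H(T/4)+2\eta^2e^{-T/4}\le C\eta^2/T.\tag{8}$$

Let $\bar t\in(0,\infty]$ be the supremum of those $t$ for which all levels in $[0,t]$ are good and $\int_0^t\varepsilon<\delta$. On $[0,\bar t)\times N$, the flow of $\nabla u/|\nabla u|^2$ gives $g=\ell^2dt^2+\gamma_t$. Let $A$ be the second fundamental form of $\Sigma_t$ and $H=\operatorname{tr}A$. The variation formulas and the Gauss equation give
$$\dot\gamma=2\ell A,\qquad
\dot A=\ell(\mathrm{Ric}_\gamma-HA+2A^2)-\nabla_\gamma^2\ell,\qquad
R_\gamma=H^2-|A|^2.\tag{9}$$

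We have $A=\ell\,\nabla^2u|_{T\Sigma_t}$ and $d\ell=-\ell^3\nabla^2u(\nabla u,\cdot)$. Also, $\mathrm{Rm}(\cdot,\cdot)\nabla u$ is a skew-symmetrization of $\nabla^3u$. By Lemma 7 and the Gauss equation, $A$, $d\ell$, $\dot\ell$, $\mathrm{Ric}_\gamma$ and their $\gamma$-covariant derivatives are all $O(\varepsilon)$. Integrating in $t$, inductively on the number of derivatives, gives
$$\gamma-g_0,\ \ell-1=O(\delta),\qquad A,\ d\ell,\ \mathrm{Ric}_\gamma=O(\varepsilon)\qquad\text{in }C^{l+5}(N,g_0).\tag{10}$$
Likewise $|\mathrm{Rm}_g|=|\mathrm{Rm}_\gamma|+O(\varepsilon)$. So for small $\delta$, the conditions defining a good level hold with a fixed margin. If $\bar t<\infty$, they pass to $\Sigma_{\bar t}$, because $u$ has no interior local minimum. Therefore
$$\bar t<\infty\quad\Longrightarrow\quad\int_0^{\bar t}\varepsilon=\delta.\tag{11}$$

## 4. Reduction to a Newton equation

Put $Q(t)=\int_{\Sigma_t}(|A|^2-H^2)$.

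**Proposition 8.** *There is an analytic function $V$ near $0\in\mathbb R^k$, determined by $(N,g_0)$, with the following property. For small $\delta$, there are $C^1$ functions $z,p:[0,\bar t)\to\mathbb R^k$ and $q,b:[0,\bar t)\to\mathbb R$ such that:*

* **(i)** $|z|+|b-1|\le C\delta$, $\ |p|\le C\varepsilon$, *and* $|q|+|V(z)|\le C\varepsilon^2$;
* **(ii)** $\dot z=2p+O(\delta\varepsilon)$;
* **(iii)** $\dot p=b\nabla V(z)+O(\varepsilon^2)$;
* **(iv)** $V(z)+\dot q\ge Q-C\delta\varepsilon^2$.

*Proof.* Write $\langle\cdot,\cdot\rangle_\gamma$ for the $L^2$ product of a metric $\gamma$. A subscript $0$ refers to $g_0$.

**The potential.** Let $E(\gamma)=\int_NR_\gamma\,dV_\gamma$, so that
$$dE_\gamma(h)=-\langle\mathrm{Ric}_\gamma-\tfrac12R_\gamma\gamma,h\rangle_\gamma .$$
Its $L^2(g_0)$-gradient $\mathcal G$ is an analytic map between the Sobolev spaces $H^l$ and $H^{l-2}$ near $g_0$. Put
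$$\mathcal S=\Big\{h\in H^l:\operatorname{div}_0h=0,\ \int\operatorname{tr}_0h\,dV_0=0\Big\}.$$
This is the $L^2$-orthogonal complement of the tensors $\mathcal L_\xi g_0+cg_0$. The operator $L=-2D\mathcal G_{g_0}$ is formally self-adjoint and annihilates those tensors. On $\mathcal S$,
$$Lh=\Delta_Lh-\nabla^2\operatorname{tr}h+(\Delta\operatorname{tr}h)g_0,$$
where $\Delta_L=\nabla^*\nabla-2\mathring R$ and $\Delta=\operatorname{tr}\nabla^2$.

The operator $L+\operatorname{div}^*\operatorname{div}$ is elliptic. Indeed, by the Bianchi identity, an element $h$ of the kernel of its symbol at $\xi\ne0$ satisfies $h(\xi,\cdot)=0$. It then satisfies
$$|\xi|^2h+(\xi\otimes\xi-|\xi|^2g_0)\operatorname{tr}h=0.$$
Taking the trace and using $m\ge3$ gives $h=0$.

Thus $\mathcal K=\ker L\cap\mathcal S$ is finite-dimensional; identify it isometrically with $\mathbb R^k$. Let $\mathcal K'$ be its orthogonal complement in $\mathcal S$, and let $\Pi,\Pi'$ be the $L^2$ projections onto $\mathcal K,\mathcal K'$. The operator $L$ is an isomorphism from $\mathcal K'$ onto its $H^{l-2}$ analogue.

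Apply the analytic implicit function theorem to $\Pi'\mathcal G$. It gives metrics $g_z=g_0+z+y(z)$ for small $z\in\mathcal K$, with $y(z)\in\mathcal K'$, $y(0)=0$ and $Dy(0)=0$, such that
$$dE_{g_z}|_{\mathcal K'}=0,\qquad\|h\|_{H^l}\le C\|\mathcal G(g_z+h)\|_{H^{l-2}}\quad\text{for small }h\in\mathcal K'.\tag{12}$$
Define $V(z)=-E(g_z)$.

**The gauge.** We recall the slice construction [Eb]. Put $\varphi=\exp\xi$, where $\xi\in C^{l+4,1/2}$ is orthogonal to the Killing fields of $g_0$. For $\gamma\in C^{l+3,1/2}$, the map $(\xi,\gamma)\mapsto\operatorname{div}_{\varphi^*g_0}\gamma$ is smooth into $C^{l+2,1/2}$. Its $\xi$-derivative at $(0,g_0)$ is $-\operatorname{div}_0\mathcal L_\xi g_0$, which is invertible on the complement of the Killing fields.

The implicit function theorem gives a smooth map $\xi(\gamma)$ for which this divergence is dual to a Killing field of $g_0$. The divergence is also orthogonal to all Killing fields of the nearby metric $\varphi^*g_0$, so it vanishes. Thus $\psi=\varphi^{-1}$ satisfies $\operatorname{div}_0\psi^*\gamma=0$.

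Apply this to $\gamma_t$, and choose $c(t)>0$ so that $\hat\gamma=c\,\psi^*\gamma$ lies in $g_0+\mathcal S$. By (10), $\psi$ is $O(\delta)$-close to the identity, $c=1+O(\delta)$ and $\dot c=O(\varepsilon)$. Moreover,
$$\partial_t\psi^*=\psi^*\partial_t+\mathcal L_\zeta\psi^*,\qquad\|\zeta\|_{C^{l+2}}\le C\varepsilon .$$
Put $\hat A=\psi^*A$ and $\hat\ell=\ell\circ\psi$. Let $b(t)$ be the mean of $\ell$ on $\Sigma_t$, so that $\hat\ell=b+O(\varepsilon)$. Ricci tensors and Hessians are unchanged by constant scaling. Hence (9) gives, in $C^0$,
$$\partial_t\hat\gamma=2\hat A+\mathcal L_\zeta g_0+\dot c\,g_0+O(\delta\varepsilon),\tag{13}$$
$$\partial_t\hat A=b\,\mathrm{Ric}_{\hat\gamma}-\nabla^2_{\hat\gamma}\hat\ell+O(\varepsilon^2),\tag{14}$$
$$R_{\hat\gamma}=O(\varepsilon^2),\qquad-E(\hat\gamma)=Q+O(\delta\varepsilon^2).\tag{15}$$

Write $\hat\gamma=g_z+h$, with $z=\Pi(\hat\gamma-g_0)$ and $h\in\mathcal K'$. By (10) and (12), $z=O(\delta)$ and $\|h\|_{H^l}\le C\varepsilon$. Projecting (13), and using $Dy(z)=O(\delta)$, gives in $L^2$
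$$\dot z=2\Pi\hat A+O(\delta\varepsilon),\qquad\dot h=2\Pi'\hat A+O(\delta\varepsilon).\tag{16}$$

**The momentum.** Let $e_a(z)=\partial g_z/\partial z_a$. Let $\phi_a(z)$ be the mean-zero solution of
$$\Delta_{g_z}\phi_a=\operatorname{div}_{g_z}\operatorname{div}_{g_z}e_a .$$
Then $\tilde e_a=e_a-\phi_ag_z$ depends smoothly on $z$, has zero double divergence for $g_z$, and satisfies $\tilde e_a(0)=e_a(0)$. Define
$$p_a=\langle\hat A,\tilde e_a(z)\rangle_{g_z}.$$
Then $p=\Pi\hat A+O(\delta\varepsilon)$, and (16) proves (ii).

Differentiate $p_a$ using (14) and $\dot z=O(\varepsilon)$. We have $\nabla^2_{\hat\gamma}\hat\ell=\nabla^2_{g_z}\hat\ell+O(\varepsilon^2)$, and $\nabla^2_{g_z}\hat\ell$ is orthogonal to $\tilde e_a$. Since $R_{\hat\gamma}=O(\varepsilon^2)$ and $h=O(\varepsilon)$,
$$\dot p_a=b\langle\mathrm{Ric}_{\hat\gamma},e_a-\phi_ag_z\rangle_{g_z}+O(\varepsilon^2)=-b\,dE_{\hat\gamma}(e_a)+O(\varepsilon^2).$$
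Differentiating the first identity in (12) with respect to $z_a$ shows that $d^2E_{g_z}(e_a,h)=0$. Therefore
$$dE_{g_z+h}(e_a)=-\partial_aV(z)+O(\varepsilon^2),$$
which proves (iii).

**The transverse directions.** Apply the trapezoid rule to the derivative of $\tau\mapsto E(g_z+\tau h)$ on $[0,1]$. Since $dE_{g_z}(h)=0$,
$$E(\hat\gamma)-E(g_z)=\tfrac12dE_{\hat\gamma}(h)+O(\varepsilon^3).$$
With (15) and $\varepsilon\le\delta$, this becomes
$$V(z)=Q-\tfrac12\langle\mathrm{Ric}_{\hat\gamma},h\rangle_0+O(\delta\varepsilon^2).\tag{17}$$

Set $q=\frac12\langle\hat A,h\rangle_0$. All the bounds in (i) now follow. Since $\operatorname{div}_0h=0$, we have $\langle\nabla^2_{\hat\gamma}\hat\ell,h\rangle_0=O(\delta\varepsilon^2)$. So (14) and (16) give
$$\dot q=\tfrac12\langle\mathrm{Ric}_{\hat\gamma},h\rangle_0+\|\Pi'\hat A\|_0^2+O(\delta\varepsilon^2).$$
Adding (17) proves (iv). ∎

The indefinite terms cancel in this last step, so no sign condition on $\Delta_L$ is needed. If $k=0$, the terms involving $z$, $p$ and $V$ are simply absent.

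## 5. Proof of Theorem 1

**Proposition 9.** *There are $\delta>0$, $\beta\in(0,1/4]$ and $T_0\ge4$, depending only on $(N,g_0)$, such that whenever $T\ge T_0$ and $3T<\bar t$,*
$$\mathcal H(T)-\mathcal H(2T)\le\tfrac1{100}\mathcal H(T/4)+CT^{-1-2\beta}.$$

*Proof.* Apply Theorem 2 to $V$ with $\kappa=\delta$ and $\sigma=T^{-3}$. For small $\delta$, we have $z(t)\in U$. Choose $T_0$, depending on $\delta$, so that for $T\ge T_0$,
$$\sigma<\sigma_0,\qquad\max\{\sigma^\alpha,\ |\log\sigma|^{-1},\ T^{-1}\}\le\delta .$$
By (8), we may also assume that $\varepsilon^2+\sigma\le\sigma^{1/4}$ on $[T/2,3T]$. On this interval, define
$$\theta(t)=\frac{\log(\varepsilon(t)^2+\sigma)}{\log\sigma}.$$
Then $1/4\le\theta\le1$ and $|\dot\theta|\le\delta$ almost everywhere.

Since $|V(z)|\le C\varepsilon^2$,
$$\Big|V\log\frac{|V|}{\varepsilon^2+\sigma}\Big|\le C(\varepsilon^2+\sigma).$$
Hence Theorem 2 gives $dV(W)=\theta V+O(\delta\varepsilon^2+\sigma)$ along $z(t)$. By Proposition 8(i)–(iii),
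$$\frac d{dt}\langle W(z),p\rangle=2\langle DW\,p,p\rangle+b\,dV(W)+O(\delta\varepsilon^2)\ge\theta V-C(\delta\varepsilon^2+\sigma).$$
Adding $\theta$ times Proposition 8(iv), we obtain
$$\frac d{dt}\big(\langle W(z),p\rangle+\theta q\big)\ge\theta Q-C(\delta\varepsilon^2+\sigma).\tag{18}$$

It remains to control the normal components of $\nabla^2u$. We have $\nabla^2u(\nu,\cdot)=\frac\ell2dw$ and $H=-\ell\,\nabla^2u(\nu,\nu)$. Since $1/2<\ell<2$, there is an absolute constant $C_1$ with
$$\tfrac14|A|^2-H^2\ge\ell\big(\tfrac18|\nabla^2u|^2-C_1|\nabla w|^2\big).$$
By the coarea formula,
$$\theta Q\ge-\tfrac18\mathcal H'-C_1\int_{\Sigma_t}\ell|\nabla w|^2.\tag{19}$$

Put $J(t)=\int_{\Sigma_t}(w-1)\partial_\nu w$. The divergence theorem and $w-1=O(\delta)$ give
$$\dot J=\int_{\Sigma_t}\ell\big(|\nabla w|^2+2(w-1)|\nabla^2u|^2\big)=\int_{\Sigma_t}\ell|\nabla w|^2+O(\delta\varepsilon^2).\tag{20}$$
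The oscillation of $w$ on $\Sigma_t$ is $O(\varepsilon)$. So (7) gives $|J|\le C(\delta\mathcal H+\varepsilon^2)$.

Set $\mathcal F=\langle W(z),p\rangle+\theta q+C_1J$. By (18)–(20),
$$\dot{\mathcal F}\ge-\tfrac18\mathcal H'-C(\delta\varepsilon^2+\sigma),\qquad|\mathcal F|\le C(\sigma^\alpha\varepsilon+\varepsilon^2+\delta\mathcal H).$$
Integrate against a cutoff $0\le\chi\le1$ supported in $[T/2,3T]$, equal to $1$ on $[T,2T]$, with $|\chi'|\le C/T$. This yields
$$\mathcal H(T)-\mathcal H(2T)\le C\int_{T/2}^{3T}(\delta\varepsilon^2+\sigma)+\frac CT\int_{T/2}^{3T}(\sigma^\alpha\varepsilon+\varepsilon^2+\delta\mathcal H).$$
By (8) and Cauchy–Schwarz, $\int_{T/2}^{3T}\varepsilon\le C$. Using (8) again, the right-hand side is at most
$$C\delta\,\mathcal H(T/4)+C(T^{-2}+T^{-1-3\alpha}).$$
The constant $C$ is independent of $\delta$. Fix $\delta$ with $C\delta\le1/100$, and put $2\beta=\min\{3\alpha,1/2\}$. ∎

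**A discrete comparison.** Put $a_j=2^j\mathcal H(2^j)$ for $j\ge0$, so that $a_j\le\eta^2\le1$. Fix $j_0$ with $2^{j_0}\ge T_0$, and let $j_1$ be any integer with $3\cdot2^{j_1}<\bar t$. Proposition 9 gives
$$a_j\le\tfrac12a_{j+1}+\tfrac1{25}a_{j-2}+C4^{-\beta j}\qquad(j_0\le j\le j_1).$$
Define
$$B_j=C'4^{-\beta j}+\eta^24^{\beta(j-j_1)},\qquad C'=\max\{5C,4^{\beta j_0}\}.$$
Since $4^\beta\le\sqrt2$, we have $\frac12B_{j+1}+\frac1{25}B_{j-2}\le\frac45B_j$. So $B_j$ satisfies the reverse of the inequality for $a_j$. Also $a_j\le B_j$ outside $[j_0,j_1]$. A positive maximum of $a_j-B_j$ would therefore be at most $\frac12+\frac1{25}$ times itself, which is impossible. Hence
$$a_j\le\min\big\{\eta^2,\ C'4^{-\beta j}+\eta^24^{\beta(j-j_1)}\big\}\qquad(j\ge0).\tag{21}$$
By Cauchy–Schwarz and (8) with $T=2^{j+2}$,
$$\int_{2^{j+1}}^{2^{j+2}}\varepsilon\le C\big(\sqrt{a_j}+\eta2^{-j}\big).\tag{22}$$

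**The coordinates extend to infinity.** Suppose $\bar t<\infty$. Take $j_1$ maximal, so that $\bar t\le2^{j_1+3}$. By (11), (21), (22) and $\varepsilon\le\eta$,
$$\delta=\int_0^{\bar t}\varepsilon\le C\eta+C\sum_{j=0}^{j_1+1}\Big(\min\{\eta,2^{-\beta j}\}+\eta2^{\beta(j-j_1)}\Big)\le C\sqrt\eta .$$
Here $\delta$ and $C$ are fixed, while $\eta$ can be made arbitrarily small by starting at a later level $t_i$. For such a choice we get a contradiction, so $\bar t=\infty$.

**Convergence.** Letting $j_1\to\infty$ in (21) gives $a_j\le C'4^{-\beta j}$. By (22),
$$\int_t^\infty\varepsilon\le Ct^{-\beta}\qquad(t\ge1).$$
By Lemma 7, the Lie derivative of $g$ along $\partial_t=\nabla u/|\nabla u|^2$ is $O(\varepsilon)$, and so are all its covariant derivatives. Integrate in $t$, inductively on the number of derivatives. The translates of $g$ to $[0,1]\times N$ then converge in every $C^j$, at rate $O(t^{-\beta})$, to a translation-invariant metric $\ell_\infty^2dt^2+\gamma_\infty$.

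Along the levels supplied by Lemma 6, $\ell\to1$ and the level sets converge to $(N,g_0)$. Hence $\ell_\infty=1$ and $(N,\gamma_\infty)$ is isometric to $(N,g_0)$. Compose the flow coordinates with this isometry to obtain $\Phi$. Its image $\{u\ge1\}$ has relatively compact complement because $u$ is proper, and $t=u$ is harmonic. This proves Theorem 1. ∎

## References

[An] M. T. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[BP] J. M. Burgos, M. Paternain, *On the Lagrange–Dirichlet converse in dimension three*, arXiv:2208.01139.

[CC1] J. Cheeger, T. H. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CC2] J. Cheeger, T. H. Colding, *On the structure of spaces with Ricci curvature bounded below I*, J. Differential Geom. 46 (1997).

[ClM] R. Cluckers, D. J. Miller, *Stability under integration of sums of products of real globally subanalytic functions and their logarithms*, Duke Math. J. 156 (2011).

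[CM] T. H. Colding, W. P. Minicozzi II, *On uniqueness of tangent cones for Einstein manifolds*, Invent. Math. 196 (2014).

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[Eb] D. G. Ebin, *The manifold of Riemannian metrics*, Proc. Sympos. Pure Math. 15 (1970).

[HY] I. Halupczok, Y. Yin, *Lipschitz stratifications in power-bounded o-minimal fields*, J. Eur. Math. Soc. 20 (2018).

[Ko] N. Koiso, *Einstein metrics and complex structures*, Invent. Math. 73 (1983).

[LR] J.-M. Lion, J.-P. Rolin, *Théorème de préparation pour les fonctions logarithmico-exponentielles*, Ann. Inst. Fourier 47 (1997).

[Pal] V. P. Palamodov, *Stability of motion and algebraic geometry*, Amer. Math. Soc. Transl. Ser. 2, 168 (1995).

[Par] A. Parusiński, *Lipschitz stratification of subanalytic sets*, Ann. Sci. École Norm. Sup. 27 (1994).

[Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

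[So] C. Sormani, *Busemann functions on manifolds with lower bounds on Ricci curvature and minimal volume growth*, J. Differential Geom. 48 (1998).

[YZ1] Z. Yan, X. Zhu, *Uniqueness of the asymptotic limits for Ricci-flat manifolds with linear volume growth*, arXiv:2510.00420, revised version.

[YZ2] Z. Yan, X. Zhu, *Uniqueness of the asymptotic limits for Ricci-flat manifolds with linear volume growth II*, arXiv:2601.01623.

[Z] X. Zhu, *On the geometry at infinity of manifolds with linear volume growth and nonnegative Ricci curvature*, Trans. Amer. Math. Soc. (2025).
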